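\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin={2.5cm,2.5cm},vmargin={3cm,3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\mean}{\operatorname*{mean}}

\title{The ground state threshold for global well-posedness of the negative energy NV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
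\maketitle

\begin{abstract}
We study the lifespan of solutions of the two-dimensional Novikov-Veselov equation at a fixed energy $E<0$. If $E$ lies below the spectrum of $-\Delta+v_0$, we prove that the solution with datum $v_0\in H^s(\R^2)$, $s>-1$, is global, whatever its size. Both conditions are sharp. Among the Schwartz data with an eigenvalue below $E$, an open and dense set leads to blow-up in finite time, and the flow is discontinuous in $H^{-1}$. Global existence comes from a family of conserved determinants. The other results come from an explicit formula for the solution in terms of a Fredholm Pfaffian, which for compactly supported data first vanishes at the blow-up time.
\end{abstract}

\section{Introduction. Main results}

This paper is about the lifespan of real-valued solutions $v=v(t,z)$, $z=x+iy\in\C\simeq\R^2$, of the Novikov-Veselov (NV) equation at a fixed energy $E$:
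\begin{align}
\pd_t v&=8(\pd_z^3+\pd_{\bar z}^3)v+2\pd_z(vw)+2\pd_{\bar z}(v\bar w)-2E(\pd_z w+\pd_{\bar z}\bar w),\label{NV1}\\
\pd_{\bar z}w&=-3\pd_z v.\label{NV2}
\end{align}
Here $\pd_z=\frac12(\pd_x-i\pd_y)$, and \eqref{NV2} is solved by the Fourier transform, so that $v\mapsto w$ is bounded on every $H^s$. The equation goes back to Manakov \cite{M} and to Novikov and Veselov \cite{NV}. It extends KdV to the plane, and it is integrable by means of the operator $-\Delta+v-E$. It is invariant under $v\mapsto v(-t,-z)$, and the scaling $v\mapsto b^2v(b^3t,bz)$ changes $E$ into $b^2E$. The critical Sobolev exponent is $s=-1$.

\medskip

The local theory is well developed. For $E<0$, Kazeykina and Mu\~noz \cite{KM1} proved local well-posedness in $H^s$, $s>\frac12$, with a lower bound for the lifespan in terms of $|E|$. They treated $E>0$ in \cite{KM2}. For $E=0$, the range $s>\frac12$ of Angelopoulos \cite{A} was extended to $s>-\frac34$ by Adams and Gr\"unrock \cite{AG}. Recently Chapouto, Correia and Ramos \cite{CCR} reached $s>-1$ for every $E$, leaving the endpoint open.

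\medskip

Less is known about large times. For $E=0$ there are explicit solutions that blow up \cite{TT}, while data with $-\Delta+v_0\ge0$ give global solutions. This was shown for decaying data by Music and Perry \cite{MP}, and at critical regularity by Nachman, Perry and Tataru \cite{NPT}. For $E<0$, inverse scattering produces global solutions from rapidly decaying data with nonsingular scattering data \cite{GN,N,K}. Grinevich and Novikov \cite{GN} related this condition to $E$ being below the ground state. We know of no global result in Sobolev spaces for $E<0$, and of no proof of blow-up. In \cite{KM2} it is conjectured that for $E<0$ solutions are global regardless of their size, whereas the computations of Kazeykina and Klein \cite{KK} point to blow-up.

\medskip

We show that the dividing line is the ground state energy
\[
E_0(v):=\inf\big\{\|\nabla f\|_{L^2}^2+\langle v,f^2\rangle\ :\ f\in C_0^\infty(\R^2;\R),\ \|f\|_{L^2}=1\big\}.
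\]

\begin{thm}\label{GWP}
Let $E<0$ and $s>-1$. Then NV is globally well-posed on the open set $\mathcal O_s=\{v_0\in H^s(\R^2):E_0(v_0)>E\}$. Each $v_0\in\mathcal O_s$ has a solution $v\in C(\R;\mathcal O_s)$, which depends analytically on $v_0$ on bounded time intervals. If $s<\frac12$, then $\sup_{t\in\R}\|v(t)\|_{H^s}<\infty$.
\end{thm}

Thus the lifespan of any given datum is infinite once $-E$ is large. For $-1<s\le0$ it is enough that $-E\ge1+C_s\|v_0\|_{H^s}^{2/(1+s)}$. The next result shows that the threshold is exact, and disproves the conjecture of \cite{KM2}. Blow-up means that $\|v(t)\|_{H^s}\to\infty$ in finite time, for every $s>-1$.

\begin{thm}\label{BU}
Let $E<0$.
\begin{enumerate}
\item If $v_0\in C_0^\infty(\R^2)$ and $E_0(v_0)=E$, the solution is still global.
\item If $v_0\in C_0^\infty(\R^2)$, $E$ is not an eigenvalue of $-\Delta+v_0$, and the number of eigenvalues below $E$ is odd, then the solution blows up in both time directions.
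\item The solution blows up in both time directions for all $v_0$ in an open and dense subset of $\{v_0\in\mathcal S(\R^2):E_0(v_0)<E\}$.
\end{enumerate}
\end{thm}

The ground state is a simple eigenvalue. So for every $v_0\in C_0^\infty$ with $E_0(v_0)<0$, the solution is global for $E\le E_0(v_0)$ and blows up for all $E$ slightly larger. The range of $s$ is exact too.

\begin{thm}\label{IP}
Let $E<0$. There are $v_{0,n}\in C_0^\infty(\R^2)$ with $E_0(v_{0,n})>E$ and $v_{0,n}\to0$ in $H^{-1}$ such that, for every $t>0$, the solutions $v_n(t)$ do not tend to $0$ as distributions. There is also a sequence in $C_0^\infty(\R^2)$ that tends to $0$ in $H^{-1}$ and whose blow-up times tend to $0$.
\end{thm}

Let us describe the proofs. For Theorem \ref{GWP} we use perturbation determinants, in the manner of Killip, Vi\c{s}an and Zhang \cite{KVZ}. The determinant of $1+(-\Delta-E)^{-1}v$ is conserved, and below the ground state it controls a norm that is stronger than $H^{-1}$ by a logarithm. This logarithm provides the smallness needed to use a second family, the determinants of Faddeev's equation (see \cite{N,KN}). The angular means of the latter have a positive quadratic part that sees only high frequencies. No inverse problem has to be solved.

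\medskip

Theorems \ref{BU} and \ref{IP} rest on the formula
\[
v(t)=U(t)v_0-2\Delta\log\tau(t,\cdot),
\]
stated precisely as Theorem \ref{formula}. Here $U(t)$ is the linear group, and $\tau$ is a Fredholm Pfaffian built from $v_0$ and a $2\times2$ Green function of Airy type. We prove that $\tau>0$ as long as the solution exists. Along suitable rays $z=-ct$, on the other hand, $\tau$ tends to Faddeev's determinant of $v_0$, which can be negative.

The closest formula known to us is the determinantal one of Quastel and Rodriguez \cite{QR} for KPII, where the determinant is positive. The construction was suggested by the role of the extended Airy kernel for that equation \cite{QRe}. The kernel $(\la-\mu)/(\la+\mu)$ and the Pfaffian structure come from the BKP hierarchy \cite{DJKM}. For $E>0$, singularities are described by the zeros of a different determinant in \cite{LNV}.

\medskip

Two cases are not settled here. We treat $E=E_0(v_0)$ only for compactly supported data. We also do not prove that \emph{every} datum with $E_0(v_0)<E$ blows up; in $H^s$ this is tied to the question, stated as open in \cite{K}, of algebraically localized traveling waves.

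\medskip

{\bf Notation.} We write $X\lesssim Y$ for $X\le CY$, and $\langle z\rangle=(1+|z|^2)^{1/2}$. The Schatten norms are $\|\cdot\|_p$, and $\det_2$ is the regularized determinant \cite{S}. Transposes $A^T$ are taken without complex conjugation. The space $Y^k$ has the norm $\|\langle z\rangle v\|_{H^k}$, and $Y^\infty=\bigcap_k Y^k$.

\section{Conserved determinants for negative energies}

\subsection{Preliminaries}

By scaling we take $E=-4$ from now on, and we replace $t$ by $t/8$. Put
\[
L_0=-\Delta+4,\quad L=L_0+v,\quad A_0=\pd_z^3+\pd_{\bar z}^3,\quad A_1=\tfrac14(w\pd_z+\bar w\pd_{\bar z}),\quad A=A_0+A_1.
\]
The equation becomes $\pd_tv=F(v)=F_1(v)+F_2(v)$, where
\[
F_1(v)=A_0v+\pd_zw+\pd_{\bar z}\bar w,\qquad F_2(v)=\tfrac14\big(\pd_z(vw)+\pd_{\bar z}(v\bar w)\big).
\]
The operator $F_1$ is a Fourier multiplier with imaginary symbol, and $U(t)=e^{tF_1}$. The Leibniz rule and \eqref{NV2} give Manakov's operator identities
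\begin{equation}\label{Lax}
-F_1(v)=[v,A_0]+L_0A_1+A_1^TL_0,\qquad -F_2(v)=vA_1+A_1^Tv.
\end{equation}
Their sum is $LA+A^TL=-F(v)$. We take the local theory from \cite[Theorem 1.1]{CCR}.

\begin{thm}[\cite{CCR}]\label{LWP}
Let $s>-1$ and $R>0$. There is $T>0$ such that all $v_0\in H^\infty$ with $\|v_0\|_{H^s}<R$ have smooth solutions on $[0,T]$, and $v_0\mapsto v$ extends to an analytic map from this ball of $H^s$ to $C([0,T];H^s)$.
\end{thm}

Iteration gives a solution on a maximal interval $[0,T^*)$, with $\|v(t)\|_{H^s}\to\infty$ if $T^*<\infty$. On compact subintervals it is analytic in $v_0$ and is a limit of smooth solutions.

Additional integer derivatives persist. Indeed, $v_0\in H^{s+k}$ if and only if $h\mapsto v_0(\cdot+h)$ is $C^k$ with values in $H^s$, and the solution map is analytic and commutes with translations. By the chain rule, $v\in C([0,T^*);H^{s+k})$, with analytic dependence on $v_0\in H^{s+k}$. In particular, $T^*$ does not depend on $s$ when $v_0\in H^\infty$.

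\subsection{The determinants}

Let $a\in\R^2$, with $a=0$ or $|a|=\kappa\ge4$. Conjugation by $e^{a\cdot(x,y)}$ turns $L_0$ into the multiplier $p_a(\eta)=|\eta|^2-2ia\cdot\eta-|a|^2+4$. Define
\[
K_a(v)=\frac{|p_a|^{1/2}}{p_a}(-i\nabla)\ v\ |p_a|^{-1/2}(-i\nabla).
\]
Since $1/p_a$ is locally integrable, $K_a(v)$ is Hilbert-Schmidt when $\hat v\in C_0^\infty$, and then
\[
\tr K_a(v)^2=\frac1{(2\pi)^4}\int Q_a(\xi)|\hat v(\xi)|^2d\xi,\qquad Q_a(\xi)=\int\frac{d\eta}{p_a(\eta)p_a(\eta+\xi)}.
\]
Write $|\xi|=4\sinh\alpha$ and $\kappa=2\cosh\alpha_\kappa$, with $\alpha,\alpha_\kappa\ge0$. In Appendix \ref{AppA} we compute
\begin{equation}\label{Q}
Q_0(\xi)=\frac{\pi\alpha}{2\sinh2\alpha},\qquad \mean_{|a|=\kappa}Q_a(\xi)=\frac{\pi(\alpha-\alpha_\kappa)_+}{2\sinh2\alpha}.
\end{equation}
The first formula shows that the self-adjoint operator $K_0(v)=L_0^{-1/2}vL_0^{-1/2}$ satisfies
\begin{equation}\label{HS}
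\|K_0(v)\|_2^2\sim\int\frac{\log(2+|\xi|)}{\langle\xi\rangle^2}|\hat v|^2d\xi.
\end{equation}
So $K_0$ is continuous on $H^s$, $s>-1$, and $E_0(v)>E$ if and only if $1+K_0(v)>0$. Rescaling \eqref{HS} gives the sufficient condition stated after Theorem \ref{GWP}. Next put
\[
q_\kappa(v)=\frac1{(2\pi)^4}\int\mean_{|a|=\kappa}Q_a\ |\hat v|^2d\xi,\qquad l_\kappa(v)=\kappa^{-2}\int_{|\xi|\le10\kappa}|\hat v|^2d\xi.
\]
By \eqref{Q}, the weight in $q_\kappa$ is nonnegative, vanishes for $|\xi|\le\kappa$, is $O(\kappa^{-2})$ for $|\xi|\le10\kappa$, and is comparable to $|\xi|^{-2}\log(|\xi|/\kappa)$ for $|\xi|\ge10\kappa$.

\begin{lem}\label{S3}
For $|a|=\kappa\ge4$ we have $\|K_a(v)\|_3^2\lesssim l_\kappa(v)+q_\kappa(v)$.
\end{lem}

\begin{proof}
We first claim that $|\{|p_a|<r\}|\lesssim r^2/\kappa^2$. Take $a=(\kappa,0)$. If $r\le\kappa^2/4$, the imaginary part of $p_a$ confines $\eta_1$, and then the real part confines $\eta_2$, to sets of length $O(r/\kappa)$. If $r\ge\kappa^2/4$, the set lies in $|\eta|^2\le5r$. This proves the claim, which says that $|p_a|^{-1/2}$ has norm $O(\kappa^{-1/2})$ in $L^{4,\infty}$.

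Split $v=v'+v''$ at frequency $10\kappa$. Cwikel's theorem \cite{C,S} bounds $fg(-i\nabla)$ in the weak Schatten class of order $4$, hence in $\|\cdot\|_6$, by $C\|f\|_{L^4}\|g\|_{L^{4,\infty}}$. With $f=|v'|^{1/2}$ and H\"older's inequality, $\|K_a(v')\|_3\lesssim\kappa^{-1}\|v'\|_{L^2}$.

If $|\xi|\ge10\kappa$ and $|\eta+\xi|\ge|\eta|$, then $|p_a(\eta+\xi)|\gtrsim|\xi|^2+|\eta|^2$. The claim gives $\int_{|\eta|\le2\kappa}|p_a|^{-1}\lesssim1$, and $|p_a|\gtrsim|\eta|^2$ elsewhere. By symmetry, $\int|p_a(\eta)p_a(\eta+\xi)|^{-1}d\eta\lesssim|\xi|^{-2}\log(|\xi|/\kappa)$. Hence $\|K_a(v'')\|_2^2\lesssim q_\kappa(v)$.
\end{proof}

Define
\[
D(v)={\det}_2(1+K_0(v)),\qquad \mathcal E_\kappa(v)=\frac12q_\kappa(v)+\sum_{n\ge3}\frac{(-1)^n}n\mean_{|a|=\kappa}\tr K_a(v)^n.
\]
By Lemma \ref{S3} there is $\ve_0>0$, independent of $\kappa$, such that on the set $l_\kappa+q_\kappa<\ve_0$ the series converges and
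\begin{equation}\label{cubic}
|\mathcal E_\kappa-\tfrac12q_\kappa|\lesssim(l_\kappa+q_\kappa)^{3/2}.
\end{equation}

\begin{lem}[Conservation laws]\label{cons}
Along any solution in $H^s$, $s>-1$, $D(v)$ is constant, and $\mathcal E_\kappa(v)$ is constant on each time interval where $l_\kappa+q_\kappa<\ve_0$.
\end{lem}

\begin{proof}
Let $\hat v\in C_0^\infty(\R^2\setminus\{0\})$. Conjugate \eqref{Lax} by the exponential, keep the same letters, and put $\Gamma=p_a(-i\nabla)^{-1}$. We claim that
\begin{equation}\label{tele}
\tr\big((\Gamma v)^{n-1}\Gamma F_1(v)\big)=\tr\big((\Gamma v)^{n-2}\Gamma F_2(v)\big),\qquad n\ge3,
\end{equation}
where traces are written as integrals on the Fourier side. After inserting \eqref{Lax}, every integral converges absolutely: the factors $1/p_a$ depend on different variables, and the integrand is $O(|\eta|^{3-2n})$ at infinity. So we may permute factors cyclically. The commutator contributes $0$, because $A_0$ commutes with $\Gamma$. Both sides then equal
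\[
-\tr\big((\Gamma v)^{n-1}A_1\big)-\tr\big((v\Gamma)^{n-1}A_1^T\big).
\]
For $n=2$ the left side of \eqref{tele} vanishes, since $F_1$ has an imaginary symbol.

For $a=0$, and for the mean over $|a|=\kappa$, these traces are bounded multilinear forms on $L^2$. So the identities extend to $v\in H^\infty$. They make the series for the directional derivative $d\mathcal E_\kappa(v)[F(v)]$ telescope to $0$. Likewise $dD(\zeta v)[F(\zeta v)]=0$ for small real $\zeta$, and then for $\zeta=1$ by analyticity. This proves the lemma for smooth solutions. The general case follows by approximation, as both functionals are continuous on $H^s$.
\end{proof}

\section{Global well-posedness}

In this section we prove Theorem \ref{GWP}. By Section 2.1 and time reversal, it is enough to take $-1<s<\frac12$ and to show that $v(t)$ stays in $\mathcal O_s$ and is bounded in $H^s$ on $[0,T^*)$.

Since $D(v(t))=D(v_0)>0$, the operator $1+K_0(v(t))$ stays invertible, hence positive. So $v(t)\in\mathcal O_s$, and the eigenvalues $\nu_j>-1$ of $K_0(v(t))$ satisfy
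\[
\sum_j\big(\nu_j-\log(1+\nu_j)\big)=-\log D(v_0)=:M.
\]
Each term is at least $c\min(\nu_j^2,|\nu_j|)$, so $\sum\nu_j^2\lesssim M+M^2$. By \eqref{HS},
\begin{equation}\label{log}
l_\kappa(v(t))\lesssim\frac{M+M^2}{\log\kappa}\qquad\text{for all }t<T^*,\ \kappa\ge4.
\end{equation}
Fix a small $\ve>0$. Choose $\kappa_0$ so that $l_\kappa(v(t))\le\ve$ and $q_\kappa(v_0)\le\ve$ for all $\kappa\ge\kappa_0$ and $t<T^*$. By Lemma \ref{cons}, \eqref{cubic} and continuity in time, $q_\kappa(v(t))$ remains $O(\ve)$, and
\[
q_\kappa(v(t))\lesssim q_\kappa(v_0)+l_\kappa(v_0)^{3/2}+l_\kappa(v(t))^{3/2}.
\]
Multiply by $\kappa^{2+2s}$ and sum over $\kappa\in\{\kappa_0,2\kappa_0,4\kappa_0,\dots\}$. Since $s>-1$, the sum of $\kappa^{2+2s}q_\kappa(v)$ is at most $C\|v\|_{H^s}^2$, and it controls the frequencies $|\xi|\ge10\kappa_0$ of this norm. The lower frequencies are bounded by \eqref{log}. Therefore
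\[
\|v(t)\|_{H^s}^2\lesssim C(v_0,\kappa_0)+\sum_\kappa\kappa^{2+2s}\big(l_\kappa(v_0)^{3/2}+l_\kappa(v(t))^{3/2}\big).
\]
If $s<0$, then $\sum\kappa^{2+2s}l_\kappa(v)^{3/2}\lesssim\ve^{1/2}\|v\|_{H^s}^2$ for $v=v_0$ and $v=v(t)$, and the last term is absorbed on the left. If $0\le s<\frac12$, choose $r<0$ with $3r>2s-1$. Then $l_\kappa(v)\lesssim\kappa^{-2-2r}\|v\|_{H^r}^2$, so the same sum is $O(\|v\|_{H^r}^3)$. This is bounded by the previous case. \qed

\section{Estimates for a time-dependent Green function}

For $\la\in\C\setminus\{0\}$ and $t>0$ put $\la^*=1/\bar\la$ and
\[
e_\la(z)=\exp(\la z+\bar z/\la),\qquad\phi_\la(z)=e_\la(z)\exp\big(-t(\la^3+\la^{-3})\big).
\]
Then $L_0\phi_\la=0$, $\pd_t\phi_\la=-A_0\phi_\la$, $\phi_{\la^*}=\overline{\phi_\la}$, and $\phi_\la(z)\phi_{-\la}(z')=e_\la(z-z')$. The kernel $G$ of $L_0^{-1}$ and Faddeev's Green function $G_\la$, $|\la|\ge1$, are
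\[
G(z)=\frac1{2\pi}\int_1^\infty e^{-|z|(r+1/r)}\frac{dr}r,\qquad G_\la=G+H_\la,\qquad H_\la(z)=-\frac1{2\pi}\re\int_1^\la e_\nu(z)\frac{d\nu}\nu.
\]
As $e_\nu$ is real for $|\nu|=1$, the last integral does not depend on the path, and $H_\la=0$ for $|\la|=1$. Also $H_{\la^*}=-H_\la$ and $H_{-\la}(z)=H_\la(-z)$. For $v\in C_0^\infty$ we set
\[
D(\la;v)={\det}_2(1+G_\la v),\qquad\text{so that }D(1;v)=D(v).
\]
Whenever $v$ has compact support, such operators act on $L^2(B)$, for a disc $B$ containing the support.

Let $\omega=e^{2\pi i/3}$ and let $S_j$, $j\in\mathbb Z/3\mathbb Z$, be the open sector between the rays through $\omega^j$ and $\omega^{j+1}$. On these rays $\phi_\la$ decays rapidly as $\la\to0$ and as $\la\to\infty$. With boundaries oriented positively, define
\begin{equation}\label{I}
I(\Omega,\Omega')=\frac1{16\pi^2i}\int_{\pd\Omega}\int_{\pd\Omega'}\phi_\la(z)\phi_\mu(z')\,\frac{\la-\mu}{\la+\mu}\,\frac{d\mu}\mu\frac{d\la}\la,
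\end{equation}
\[
r_{jk}(z,z')=I(S_j,S_k),\qquad g_{jk}(z,z')=\sigma_{jk}G(z-z')+r_{jk}(z,z'),
\]
where $\sigma_{j,j\pm1}=\pm1$ and $\sigma_{jj}=0$. The $r_{jk}$ are smooth. They are real, as one sees from the substitution $(\la,\mu)\mapsto(\la^*,\mu^*)$. Moreover $g_{jk}(z,z')=-g_{kj}(z',z)$ and $\sum_jg_{jk}=0$. Let $\bg$ and $J$ be the $2\times2$ matrices $(g_{jk})$ and $(\sigma_{jk})$, $j,k\in\{0,1\}$. Our Green function is
\[
\bG^t(z,z')=\bg(z,z')J^{-1}=G(z-z')\,\mathrm{Id}+\bR^t(z,z').
\]
On the diagonal, $\bR^t(z,z)=\rho_t(z)\,\mathrm{Id}$ with $\rho_t(z)=r_{01}(z,z)$.

The entries of $\bG^t$ are exponentially large for small $t$. The main point is that a change of frame makes them small.

\begin{lem}[Estimates for the Green function]\label{key}
Fix $T>0$ and put $m_t(z)=\langle t^{-1/3}z\rangle^{-1/8}$. For $0<t\le T$ there are measurable, locally bounded matrices $\Psi_t(z)$ of determinant $\pm1$ such that, with constants depending only on $T$,
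\begin{align}
|\Psi_t(z)\bG^t(z,z')\Psi_t(z')^{-1}|&\lesssim m_t(z)m_t(z')\big(1+|z-z'|^{-1/2}\big),\label{k1}\\
|\Psi_t(z)(\nabla_z+\nabla_{z'})\bG^t(z,z')\Psi_t(z')^{-1}|&\lesssim|z|^{-1}\qquad\text{if }\tfrac12|z|\le|z'|\le2|z|,\label{k2}\\
\rho_t(z)&=-\frac1{4\pi}\log\frac{|z|+t^{1/3}}{3t}+O\big(m_t(z)^2\big).\label{k3}
\end{align}
Furthermore, if $|\la_0|>1$ and $\la_0^3\notin\R$, there are $c\in\C$ and invertible matrices $\Theta_t$ such that
\begin{equation}\label{k4}
\Theta_t\bG^t(z+ct,z'+ct)\Theta_t^{-1}-\operatorname{diag}(G_{\la_0},G_{-\la_0})(z-z')\longrightarrow0
\end{equation}
as $t\to\infty$, locally uniformly in $z,z'$.
\end{lem}

\begin{cor}[The Pfaffian]\label{pf}
There is a continuous function $P_t(v)$ on $(0,\infty)\times Y^0$, entire in $v$ and real for real $v$, such that $P_t(0)=1$ and
\[
P_t(v)^2={\det}_2(1+\bG^tv)\qquad\text{for }v\in C_0^\infty.
\]
As $t\to0$, $P_t(v)\to1$ uniformly on bounded subsets of $Y^0$. For $v\in C_0^\infty$, and $\la_0,c$ as in \eqref{k4},
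\begin{equation}\label{limit}
\lim_{t\to\infty}P_t\big(v(\cdot-ct)\big)=D(\la_0;v).
\end{equation}
\end{cor}

\begin{proof}
Call a Hilbert-Schmidt operator $K$ \emph{paired} if $\det_2(1+\zeta K)=f(\zeta)^2$ for an entire function $f$ with $f(0)=1$, and set $\Pf K=f(1)$. These notions depend only on the numbers $\tr K^n$, $n\ge2$. Since $|f(\zeta)|\le\exp(|\zeta|^2\|K\|_2^2/4)$, Vitali's theorem shows that the paired operators form a closed set, on which $\Pf$ is continuous.

A product of antisymmetric matrices $X,Z$ is paired, because $\det(1+\zeta XZ)$ is the determinant of the antisymmetric matrix $\left(\begin{smallmatrix}\zeta X&1\\-1&Z\end{smallmatrix}\right)$. For $v\in C_0^\infty$, the operator $\bG^tv=\bg\,(J^{-1}v)$ is the product of an antisymmetric Hilbert-Schmidt operator and a bounded antisymmetric one. By finite rank approximation it is paired.

Let $\mathcal K_t(v)$ have the kernel $\langle z\rangle^{-1}\Psi_t(z)\bG^t(z,z')\Psi_t(z')^{-1}v(z')\langle z'\rangle$. From \eqref{k1} and $m_t(z)^2\le t^{1/12}|z|^{-1/4}$,
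\[
\|\mathcal K_t(v)\|_2\lesssim t^{1/24}\|v\|_{Y^0},\qquad 0<t\le T.
\]
For $v\in C_0^\infty$, its powers have the same traces as those of $\bG^tv$. By density $\mathcal K_t(v)$ is paired for all complex $v\in Y^0$, and we set $P_t(v)=\Pf\mathcal K_t(v)$. The Taylor coefficients of $\zeta\mapsto P_t(\zeta v)$ are polynomials in the traces. So the bound on $f$ and Cauchy's estimates show that $P_t$ is entire, is Lipschitz on bounded sets uniformly in $t\le T$, and tends to $1$ as $t\to0$. Continuity in $t$ is clear for $v\in C_0^\infty$ and follows in general by density.

Finally, $G_{-\la_0}$ is the transpose of $G_{\la_0}$, so the two blocks in \eqref{k4} give the same traces. This proves \eqref{limit}.
\end{proof}

\section{Proof of Lemma \ref{key}}

\subsection{Deformation of the contours}

We shall need the bound
\begin{equation}\label{Fad}
|G_\la(z)|\lesssim|e_\la(z)|\,(|\la||z|)^{-1/2},\qquad|\la|\ge2.
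\end{equation}
By rotation we may assume $z<0$. Then $2\pi G_\la(z)=\re\int_\la^{+\infty}e_\nu(z)\,d\nu/\nu$. Integrate along the shorter circular arc from $\la$ to $|\la|$, and then along the real axis. On the arc, $|e_\nu/e_\la|\le\exp(-c|\la||z|\theta^2)$, where $\theta$ is the angle between $\nu$ and $\la$. On the half-line, $|e_\nu/e_\la|\le\exp(-c|z|(\nu-|\la|))$. Each part gives \eqref{Fad}.

A \emph{domain of type $j$} is an open set $\Omega\subset\C\setminus\{0\}$, invariant under $\la\mapsto\la^*$ and bounded by finitely many real algebraic arcs, with the following behavior at infinity. For large $|\la|$ it is the region swept counterclockwise between two arcs whose asymptotic directions are at angles less than $\pi/6$ from $\omega^j$ and $\omega^{j+1}$. Thus $S_j$ is of type $j$.

A pair $(\Omega,\Omega')$ is \emph{transversal} if $\pd\Omega$ and $\pd(-\Omega')$ meet only at finitely many smooth points, where they cross transversally. Then \eqref{I} converges absolutely. At a crossing $\la$, put $\epsilon(\la)=1$ if $\pd(-\Omega')$ leaves $\Omega$ and $\epsilon(\la)=-1$ if it enters.

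\begin{lem}\label{deform}
Let $(\Omega,\Omega')$ be a transversal pair of types $(j,k)$ whose boundaries avoid the unit circle. Let $X$ be the set of crossings with $|\la|>1$. Then
\[
r_{jk}=I(\Omega,\Omega')+\sum_{\la\in X}\epsilon(\la)H_\la(z-z'),\qquad\sigma_{jk}=\sum_{\la\in X}\epsilon(\la).
\]
Consequently $g_{jk}=I(\Omega,\Omega')+\sum_{\la\in X}\epsilon(\la)G_\la(z-z')$.
\end{lem}

\begin{proof}
We show that $I+\frac12\sum\epsilon H_\la(z-z')$, the sum being over all crossings, depends only on the types of a transversal pair. Fix $\Omega'$ and let $u(\la)$ be the inner integral in \eqref{I}. By the Sokhotski-Plemelj formula, $u+4\pi i\,\phi_{-\la}(z')\mathbf 1_{-\Omega'}$ is holomorphic in $\C\setminus\{0\}$.

Let $\Omega_1,\Omega_2$ have the same type, and put $\chi=\mathbf 1_{\Omega_1}-\mathbf 1_{\Omega_2}$. Near $0$ and $\infty$, on the support of $\chi$, the function $u$ is bounded and $\phi_\la(z)$ decays rapidly. By Stokes' formula,
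\[
I(\Omega_1,\Omega')-I(\Omega_2,\Omega')=\frac1{4\pi}\int_{\pd(-\Omega')}\chi\,e_\la(z-z')\frac{d\la}\la=-\frac12\int_{\pd(-\Omega')}\chi\,dH_\la(z-z').
\]
The second equality holds because the integral is real, by the symmetry $\la\mapsto\la^*$. The last integral equals $\sum\epsilon H_\la$ for $\Omega_1$ minus the same sum for $\Omega_2$. So our expression does not depend on $\Omega$.

The expression changes sign when $(\Omega,z)$ and $(\Omega',z')$ are exchanged, so it does not depend on $\Omega'$ either. Passing through $S_k$ rotated by a small generic angle, we find that it equals its value for $(S_j,S_k)$, which is $r_{jk}$. Both $\epsilon$ and $H_\la$ are odd under $\la\mapsto\la^*$, and the first formula follows.

Outside the unit disc, $\pd(-\Omega')$ consists of closed curves and one unbounded curve. The latter comes from infinity near the direction $-\omega^{k+1}$, which bisects $S_{k+2}$, and leaves near $-\omega^k$, which bisects $S_{k+1}$. Hence $\sum_X\epsilon=\delta_{j,k+2}-\delta_{j,k+1}=\sigma_{jk}$.
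\end{proof}

Let $n_0=(1,0)$, $n_1=(0,1)$ and $n_2=(-1,-1)$, so that $g_{jk}=n_j\bg n_k^T$ for all $j,k$. Any two of these rows have determinant $\pm1$. If $\det\Psi'=\pm1$, then
\begin{equation}\label{frame}
\Psi\bG^t\Psi'^{-1}=(\det\Psi')\,\Psi\bg\Psi'^TJ^{-1}.
\end{equation}

\subsection{Proof of the estimates for bounded $t$}

Put
\[
\Lambda=\max\big\{(|z|/3t)^{1/2},\,10(T/t)^{1/3}\big\},\qquad\delta=(t\Lambda)^{-1/2},\qquad\la_\pm=\pm\Lambda(z/|z|)^{1/2}.
\]
Then $\Lambda\ge10$, $m_t(z)\sim(t^{1/3}\Lambda)^{-1/4}$ and $|z-3t\la_\pm^2|\lesssim1/\delta$. Choose $j_\pm$ with $\la_\pm\in\overline{S_{j_\pm}}$; necessarily $j_+\ne j_-$. Let $\Psi_t(z)$ have the rows $n_{j_\pm}/|\phi_{\la_\pm}(z)|$. Its determinant is $\pm1$, since $\phi_{\la_+}(z)\phi_{\la_-}(z)=1$. Primes will denote the same quantities at $z'$.

Let $\la_0$ be one of $\la_\pm$ and let $j$ be its index. Write $\la_0=\omega^j\Lambda e^{i\theta}$, $0\le\theta\le2\pi/3$. Consider the wedge with vertex $\la_0$ bounded by the rays $\la=\la_0+r\omega^je^{i\beta}$, $r\ge0$, where
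\[
\beta=-\frac\theta5\qquad\text{or}\qquad\beta=\frac{2\pi}3+\frac15\Big(\frac{2\pi}3-\theta\Big).
\]
For both rays, $\cos(\theta+2\beta)$ and $\cos3\beta$ are at least $\cos(2\pi/5)>0$, and $|\theta-\beta|\le4\pi/5$. Hence the wedge lies in $|\la|\ge\Lambda/2$. The wedge and its image under $\la\mapsto\la^*$ form a domain $\Omega$ of type $j$. On the rays,
\[
\la z-t\la^3=\la_0z-t\la_0^3+O(r/\delta)-3t\Lambda r^2e^{i(\theta+2\beta)}-tr^3e^{3i\beta}.
\]
The rest of the phase, $\bar z/\la-t/\la^3$, has derivative $O(t)=O(1/\delta)$ there. Therefore
\begin{equation}\label{gauss}
|\phi_\la(z)|\lesssim|\phi_{\la_0}(z)|\,e^{-cr^2/\delta^2}.
\end{equation}
All this remains true if the rays are turned by at most a small absolute angle and the vertex is moved by a sufficiently small amount.

Construct $\Omega'$, of type $k$, in the same way from $z'$ and $\la_0'\in\{\la_\pm'\}$. By the freedom just described, we may assume that the pair is transversal, and that the lines carrying the rays of $\Omega$ make angles $\gtrsim1$ with those of $\Omega'$. In view of \eqref{frame}, we must estimate $g_{jk}/W$, where $W=|\phi_{\la_0}(z)\phi_{\la_0'}(z')|$.

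In \eqref{I}, the symmetry $\la\mapsto\la^*$ preserves $|\phi_\la|$ and $|d\la/\la|$. The quotient $|\la-\mu|/|\la+\mu|$ is unchanged when both variables are reflected, and is bounded when only one is. So it suffices to integrate over the rays, with the weight
\[
\frac{|\la|+|\mu|}{|\la+\mu||\la||\mu|}\lesssim\frac{t^{1/3}}{|r-r_0|^{1/2}|r'-r_0'|^{1/2}}.
\]
Here $r_0,r_0'\in\R$ are the parameters of the point where the two lines carrying $\la$ and $-\mu$ meet. By \eqref{gauss},
\begin{equation}\label{Ibound}
|I(\Omega,\Omega')|\lesssim Wt^{1/3}(\delta\delta')^{1/2}\sim Wm_t(z)m_t(z').
\end{equation}
There are at most four crossings $\la\in X$. At each of them, $|e_\la(z-z')|=|\phi_\la(z)\phi_{-\la}(z')|\lesssim W$ and $|\la|\gtrsim(\Lambda\Lambda')^{1/2}$. Lemma \ref{deform} and \eqref{Fad} now give \eqref{k1}.

The operators $\pd_z+\pd_{z'}$ and $\pd_{\bar z}+\pd_{\bar z'}$ annihilate $G_\la(z-z')$. In \eqref{I} they replace the quotient by $\la-\mu$ and by $1/\mu-1/\la$, respectively. By \eqref{gauss} the result is $O(W\delta\delta'(1/\Lambda+1/\Lambda'))$. When $|z|\sim|z'|$ this is $O(W/(t\Lambda^2))$, which gives \eqref{k2}.

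Finally take $z'=z$, $\la_0=\la_+$ and $\la_0'=\la_-$. Then $W=1$ and $r_{jk}=\sigma_{jk}\rho_t(z)$ with $\sigma_{jk}=\pm1$. At a crossing $\phi_\la(z)\phi_{-\la}(z)=1$, so \eqref{gauss} forces $|\la-\la_0|\lesssim\delta$. Since $H_\la(0)=-\frac1{2\pi}\log|\la|$, Lemma \ref{deform} and \eqref{Ibound} give
\[
\rho_t(z)=-\tfrac1{2\pi}\log\Lambda+O\big(m_t(z)^2+\delta/\Lambda\big).
\]
As $\delta/\Lambda\sim m_t(z)^6$, this proves \eqref{k3}.

\subsection{Proof of the limit for large $t$}

We have $\phi_\la(z+ct)=e_\la(z)e^{t\Phi(\la)}$, where $\Phi(\la)=c\la+\bar c/\la-\la^3-\la^{-3}$. The stationary points of such phases were studied in \cite{K,KM1}. Write $\la_0=e^{b+i\theta}$ and take $c=6e^{2i\theta}\cosh2b+3e^{-4i\theta}$. Then the critical points of $\Phi$ are $\pm\la_0$, $\pm\la_0^*$ and $\pm e^{-2i\theta}$. The points $\pm\la_0$ are nondegenerate, and
\[
\ima\Phi(\pm\la_0)=\pm16\sinh^3b\,\sin3\theta\ne0.
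\]
Let $\gamma_\pm$ be the curve of steepest descent of $\re\Phi$ through $\pm\la_0$. On it $\ima\Phi$ is constant, while $\Phi$ is real on the unit circle. So $\gamma_\pm$ avoids the circle and the other critical points, and both its ends go to infinity in directions $\omega^j$.

Since $\Phi$ is odd, $-\gamma_\mp$ is the curve of steepest ascent through $\pm\la_0$. It meets $\gamma_\pm$ only there, and transversally. Also $-\gamma_\pm$ does not meet $\gamma_\pm$, because $\ima\Phi$ takes different values on them. The two ends of $-\gamma_\mp$ lie on opposite sides of $\gamma_\pm$, so the two ends of $\gamma_\pm$ have different directions. Thus $\gamma_\pm\cup\gamma_\pm^*$ bounds a domain $\Omega_\pm$ of some type $j_\pm$. By Lemma \ref{deform}, $\sigma_{j_+j_-}=\pm1$.

Let $\Theta_t$ have the rows $n_{j_\pm}e^{\mp t\re\Phi(\la_0)}$. In $\Theta_t\bg\Theta_t^T$ the four double integrals tend to $0$, by dominated convergence. The crossings contribute $\sigma_{j_+j_-}G_{\la_0}$ and $-\sigma_{j_+j_-}G_{-\la_0}$ to the off-diagonal entries, and nothing to the diagonal. As $\det\Theta_t=\sigma_{j_+j_-}$, formula \eqref{frame} gives \eqref{k4}. \qed

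\section{An explicit formula for the solution}

\begin{thm}\label{formula}
Let $v_0\in Y^\infty$ be real and put $\tau(t,z)=P_t(v_0(z+\cdot))$. For $0<t<T^*$ we have $\tau(t,\cdot)>0$ and
\begin{equation}\label{sol}
v(t)=U(t)v_0-2\Delta\log\tau(t,\cdot).
\end{equation}
If $v_0\in C_0^\infty$ and $T^*<\infty$, then $\tau(T^*,z)=0$ for some $z$.
\end{thm}

For $v\in C_0^\infty$ with $D(v)\ne0$, let $\cT=v(1+Gv)^{-1}$. Since $\bR^t$ is smooth, $\bR^tv$ is of trace class, and
\begin{equation}\label{factor}
P_t(v)^2=D(v)^2\,\det(1+\bR^t\cT)\,\exp\Big(-2\int\rho_tv\Big).
\end{equation}
Put $h_t(v)=\int\rho_tF_2(v)$. By \eqref{k3}, $|h_t(v)|\lesssim(1+|\log t|)\|v\|_{Y^1}^2$ for $t\le T$.

\begin{lem}\label{evol}
For real $v\in Y^3$ and $t>0$,
\begin{equation}\label{PDE}
\pd_tP_t(v)=dP_t(v)[F(v)]+h_t(v)P_t(v).
\end{equation}
\end{lem}

\begin{proof}
First let $v=\Delta u$ with $u\in C_0^\infty$ real and small. Then $w=-12\pd_z^2u$ and $F(v)$ have compact support. Let $f_1,f_2$ solve $L_0f_i=0$, and put $\psi_i=f_i-Gv\psi_i$, so that $L\psi_i=0$. The symmetric form $\cT(f_1,f_2)=\int f_2\,\cT f_1$ has derivative $\int F(v)\psi_1\psi_2$ in the direction $F(v)$.

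By \eqref{Lax}, $F(v)\psi_1=-LA\psi_1$. Moreover $A\psi_1=A_0f_1+G\xi$, where
\[
\xi=L_0A_1\psi_1-A_0(v\psi_1)\in C_0^\infty.
\]
Hence $-F(v)\psi_1=vA_0f_1+(1+vG)\xi$. We multiply by $\psi_2$ and integrate. Since $(1+Gv)\psi_2=f_2$ and $\int f_2\,\xi=\int(A_0f_2)\,v\psi_1$, we obtain
\begin{equation}\label{Tmat}
\int F(v)\psi_1\psi_2=-\cT(A_0f_1,f_2)-\cT(f_1,A_0f_2).
\end{equation}
So the derivation $\mathcal D=-\pd_t+d[F(v)]$ annihilates $\cT(\phi_\la,\phi_\mu)$. Each trace $\tr(\bR^t\cT)^n$ is an integral of products of these numbers against a kernel that is independent of $t$ and $v$. Thus $\mathcal D\det(1+\bR^t\cT)=0$. Also $\mathcal DD(v)=0$, by the proof of Lemma \ref{cons}.

The part of \eqref{Tmat} that is linear in $v$ gives
\begin{equation}\label{lin}
\int\rho_t\,F_1(\Delta u)=\int\pd_t\rho_t\,\Delta u,
\end{equation}
so $\mathcal D\int\rho_tv=h_t(v)$. Now \eqref{PDE} follows from \eqref{factor}. The smallness of $u$ is removed by analyticity in $\zeta$, applied to $\zeta u$.

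The functions $\Delta u$, $u\in C_0^\infty$, are dense in $Y^3$. Indeed, $v\in Y^3$ means $\langle\xi\rangle^3\hat v\in H^1(\R^2)$, and functions vanishing near a point are dense in $H^1(\R^2)$. The map $F:Y^3\to Y^0$ is continuous, so the right side of \eqref{PDE} is continuous on $(0,\infty)\times Y^3$. Hence \eqref{PDE}, integrated in $t$, extends to all real $v\in Y^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
By Appendix \ref{AppB}, $v\in C^1([0,T^*);Y^k)$ for all $k$. Fix $t<T^*$. By Lemma \ref{evol}, the function $p(t')=P_{t-t'}(v(t'))$ solves $p'=-h_{t-t'}(v(t'))\,p$ on $[0,t)$. By Corollary \ref{pf} it tends to $1$ as $t'\to t$. Applying this to the translates of $v$, we get
\begin{equation}\label{exp}
\tau(t,z)=\exp\int_0^t\!\!\int\rho_{t-t'}(z')\,F_2(v(t'))(z+z')\,dz'\,dt'>0.
\end{equation}

Next we claim that $\int\rho_t\Delta u=-\frac12(U(t)u)(0)$. By \eqref{k3}, the identity \eqref{lin}, integrated in $t$, extends to Schwartz functions $u$. So for $\hat u\in C_0^\infty(\R^2\setminus\{0\})$, the quantity $\int\rho_{t-t'}\Delta U(t')u$ does not depend on $t'$. By \eqref{k3}, its limit as $t'\to t$ is
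\[
-\frac1{4\pi}\int\log|z|\,\Delta U(t)u=-\frac12(U(t)u)(0).
\]
By \eqref{k2}, $|\nabla\rho_t|\lesssim1/|z|$. So both sides of the claim, the left one written as $-\int\nabla\rho_t\cdot\nabla u$, are continuous on $Y^3$, and it extends to that space. Now \eqref{exp} gives
\[
-2\Delta\log\tau(t,\cdot)=\int_0^tU(t-t')F_2(v(t'))\,dt'.
\]
By Duhamel's formula this is \eqref{sol}.

Finally let $v_0\in C_0^\infty(B)$ and $t\le T$. Then $\tau(t,z)=\Pf K$, where $K=\bG^t(\cdot-z,\cdot-z)v_0$ acts on $L^2(B)$. For large $|z|$, conjugate $K$ and $\nabla_zK$ by $\Psi_t(\cdot-z)$. By \eqref{k1} and \eqref{k2}, their Hilbert-Schmidt norms become $O(|z|^{-1/4})$ and $O(|z|^{-1})$. Therefore
\begin{equation}\label{far}
\tau=1+O(|z|^{-1/4}),\qquad\nabla\log\tau=-\tfrac12\tr\big((1+K)^{-1}K\,\nabla_zK\big)=O(|z|^{-5/4}).
\end{equation}
These bounds are uniform for complex $v_0$ in bounded subsets of $L^\infty(B)$. A further derivative in $z$ is a derivative in $v_0$ in the direction $\nabla v_0$. So Cauchy's estimate gives $\Delta\log\tau=O(|z|^{-5/4})$, which is square integrable at infinity.

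On compact sets, $\tau$ and its $z$-derivatives are continuous in $(t,z)$. If $T^*<\infty$ and $\tau(T^*,\cdot)$ had no zero, \eqref{sol} would therefore bound $\|v(t)\|_{L^2}$ as $t\to T^*$. This is impossible.
\end{proof}

\section{Blow-up and ill-posedness}

The hypotheses of Theorem \ref{BU} are invariant under $z\mapsto-z$, so it is enough to consider positive times. In item 3 one then intersects the set obtained with its reflection.

\subsection{Proof of Theorem \ref{BU}, item 1}

Suppose that $T^*<\infty$, and choose $z_0$ with $\tau(T^*,z_0)=0$. The data $(1-\ve)v_0$, $0<\ve<1$, satisfy $1+K_0\ge\ve$. By Theorem \ref{GWP} their solutions $v^\ve$ are global, and $L_0+v^\ve(T^*)\ge0$. Let $\tau^\ve>0$ be the corresponding Pfaffians at time $T^*$. By \eqref{sol},
\[
\int\varphi^2\,\Delta\log\tau^\ve\le C\|\varphi\|_{H^1}^2
\]
for Lipschitz $\varphi$ of compact support, with $C$ independent of $\ve$.

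By \eqref{far}, we can fix $R$ such that $\tau^\ve\ge\frac12$ for $|z-z_0|\ge R/e$. Let $M(r)$ be the mean of $\log\tau^\ve$ on the circle $|z-z_0|=Re^{-r}$. For $S\ge1$ take $\varphi=\min\{S,\log_+(R/|z-z_0|)\}$. The inequality becomes
\[
4\pi\Big(\int_0^SM-SM(S)\Big)\le CS.
\]
Thus $S^{-1}\int_0^SM$ has derivative at least $-C/S$, and it is at least $-\log2$ at $S=1$. So it is at least $-C-C\log S$.

On the other hand, $\tau^\ve\le C(|z-z_0|+\ve)$ for $|z-z_0|\le R$. With $\ve=e^{-S}$ this gives $S^{-1}\int_0^SM\le C-S/2$, a contradiction for large $S$. \qed

\subsection{Proof of Theorem \ref{BU}, items 2 and 3}

Suppose that $v_0\in C_0^\infty$ and $D(\la;v_0)<0$ for some $|\la|\ge1$. By continuity we may assume $|\la|>1$ and $\la^3\notin\R$. By \eqref{limit}, $\tau(t,z)<0$ at some point $(t,z)$. This inequality is an open condition on $v_0\in Y^0$. By Theorem \ref{formula}, all Schwartz data near $v_0$ blow up before time $t$.

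In item 2, the number of eigenvalues $\nu_j<-1$ of $K_0(v_0)$ is the number of negative eigenvalues of $L$, and no $\nu_j$ equals $-1$. So $D(1;v_0)=\prod(1+\nu_j)e^{-\nu_j}<0$, and item 2 follows.

For item 3, note that $C_0^\infty$ is dense in $\mathcal S$ and that $E_0(v_0)<E$ is an open condition. So the next lemma completes the proof. Its first part is the argument with generalized analytic functions of \cite{GN}.

\begin{lem}
Let $v\in C_0^\infty$ and $E_0(v)<E$. Then $D(\la;v)=0$ for some $|\la|\ge1$. For this $\la$ there is $u\in C_0^\infty$ such that $D(\la;v+\ve u)<0$ for all small $\ve>0$.
\end{lem}

\begin{proof}
Suppose that $D(\la;v)$ has no zero. Then $\psi_\la=(1+G_\la v)^{-1}e_\la$ is defined for $|\la|\ge1$, and extends to a solution of $L\psi_\la=0$ on $\R^2$. Since $G_\la$ is real and $\pd_{\bar\la}G_\la=-\overline{e_\la}/(4\pi\bar\la)$,
\[
\pd_{\bar\la}\psi_\la=\frac1{4\pi\bar\la}\Big(\int\overline{e_{-\la}}\,v\psi_\la\Big)\,\overline{\psi_\la}.
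\]
Fix $z$ and put $\mu(\la)=\psi_\la(z)/e_\la(z)$. This function is real for $|\la|=1$, and by \eqref{Fad} it tends to $1$ at infinity. Extend it by $\mu(\la^*)=\overline{\mu(\la)}$. The extension is locally Lipschitz on $\C\setminus\{0\}$ and satisfies $|\pd_{\bar\la}\mu|\le C|\mu|$ on compact sets.

By the similarity principle \cite{V}, $\mu$ is locally a holomorphic function times the exponential of a continuous one. So its zeros are isolated and have positive degree. As $\mu\to1$ at $0$ and $\infty$, there are none. Thus $\psi_1$ is a real solution of $L\psi=0$ without zeros, and
\[
\langle Lf,f\rangle=\int\psi_1^2|\nabla(f/\psi_1)|^2\ge0\qquad\text{for real }f\in C_0^\infty.
\]
This contradicts $E_0(v)<E$.

Now let $D(\la;v)=0$. Let $f_1,\dots,f_d$ and $f_1',\dots,f_d'$ be real bases of the solutions of $f=-G_\la vf$ and $f'=-G_{-\la}vf'$ on $\R^2$. The $vf_j'$ span the kernel of the transpose of $1+G_\la v$. Taking a Schur complement, we find
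\[
D(\la;v+\ve u)=c\,\ve^d\det\Big(\int uf_if_j'\Big)+O(\ve^{d+1}),
\]
with $c\ne0$ independent of $u\in C_0^\infty(B)$.

By unique continuation for $L$, each basis is linearly independent on every open set. So there are $z_1,\dots,z_d\in B$ with $\det f_i(z_k)\ne0$ and $\det f_j'(z_k)\ne0$. Take for $u$ a smooth approximation of $\pm\delta_{z_1}+\delta_{z_2}+\dots+\delta_{z_d}$. One of the two signs makes the leading coefficient negative.
\end{proof}

\subsection{Proof of Theorem \ref{IP}}

We use the standard approximation of a point interaction in the plane \cite{AGHH}. Fix a real $\chi\in C_0^\infty$ with $\|\chi\|_{L^2}=1$. Put $\chi_n=n\chi(n\,\cdot)$ and $B_n=\chi_nG\chi_n\ge0$. Let $\Pi$ be the orthogonal projection onto $\chi$. Since $G(z)=-\frac1{2\pi}\log|z|+O(1)$ near $0$, after the unitary rescaling that maps $\chi_n$ to $\chi$ we have
\[
B_n=\frac{\log n}{2\pi}\,\Pi+O(1)\qquad\text{in Hilbert-Schmidt norm.}
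\]
So the largest eigenvalue is $b_n=\frac1{2\pi}\log n+O(1)$, its eigenprojection tends to $\Pi$, and the other eigenvalues are bounded. Also $\|\chi_n^2\|_{H^{-1}}^2\sim\langle B_n\chi_n,\chi_n\rangle\le b_n$.

Take $v_{0,n}=-\chi_n^2/(b_n+1)$. Then $v_{0,n}\to0$ in $H^{-1}\cap L^1$ and $1+K_0(v_{0,n})>0$, so the solutions are global. Moreover
\[
\cT=-\chi_n(b_n+1-B_n)^{-1}\chi_n,\qquad(b_n+1-B_n)^{-1}\to\Pi\quad\text{in norm.}
\]
Fix $t>0$. After rescaling, $\chi_n\bR^t(\cdot-z,\cdot-z)\chi_n$ tends to $\rho_t(-z)\,\Pi\otimes\mathrm{Id}$ in trace norm. By \eqref{factor},
\[
\tau_n(t,z)/D(v_{0,n})\longrightarrow|1-\rho_t(-z)|\qquad\text{locally uniformly in }z.
\]
By \eqref{k3} and \eqref{sol}, outside a large disc $v_n(t)$ converges in distributions to $-2\Delta\log(1-\rho_t(-z))$. This limit is not zero. Indeed, the circular means of $\log(1-\rho_t)$ grow like $\log\log|z|$, whereas those of a harmonic function are affine in $\log|z|$.

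Now take instead $v_{0,n}=-2\chi_n^2/b_n$, which also tends to $0$ in $H^{-1}$. For fixed $t>0$, the rescaled operator $-2b_n^{-1}\chi_n\bG^t\chi_n$ tends to $-2\Pi\otimes\mathrm{Id}$ in Hilbert-Schmidt norm. Hence $\tau_n(t,0)\to\det_2(1-2\Pi)=-e^2<0$. By Theorem \ref{formula}, $T^*<t$ for large $n$. \qed

\appendix

\section{Proof of \eqref{Q}}\label{AppA}

By rotation we may take $\xi=(X,0)$, $X=4\sinh\alpha>0$. Put $\zeta=\eta-ia+\xi/2$ and $m=(\zeta_2^2+4)^{1/2}$, $\re m\ge0$. Then
\[
p_a(\eta)p_a(\eta+\xi)=\big((\zeta_1-X/2)^2+m^2\big)\big((\zeta_1+X/2)^2+m^2\big).
\]
We integrate first over the line $\ima\zeta_1=-a_1$. If $\re m<|a_1|$, all the poles lie on one side of it and the integral is $0$. If $\re m>|a_1|$, it is $2\pi/(m(X^2+4m^2))$.

Now put $\zeta_2=2\sinh u$, where $u=r+i\theta$ and $|\theta|<\pi/2$. Then $m=2\cosh u$, $d\zeta_2/m=du$, and $X^2+4m^2=8(\cosh2\alpha+\cosh2u)$. For $a=0$ this gives
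\[
Q_0=\frac\pi4\int_\R\frac{dr}{\cosh2\alpha+\cosh2r}=\frac{\pi\alpha}{2\sinh2\alpha}.
\]
For $|a|=\kappa$, on the line $\ima\zeta_2=-a_2$ the condition $\re m>|a_1|$ means $|r|>\alpha_\kappa$. It describes two symmetric arcs with endpoints $\pm\alpha_\kappa+i\theta_0$, where $\sin\theta_0=-a_2/\kappa$. The integrand has no pole in the strip, so
\[
Q_a=\frac\pi2\re\int_{\alpha_\kappa}^\infty\frac{dr}{\cosh2\alpha+\cosh(2r+2i\theta_0)}.
\]
By residues, the mean of this integrand over $|\theta_0|<\pi/2$ is $1/\sinh2\alpha$ for $r<\alpha$, and $0$ for $r>\alpha$. This proves \eqref{Q}.

\section{Persistence of the weight}\label{AppB}

Let $v_0\in Y^\infty$ and $T<T^*$, so that $v\in C([0,T];H^\infty)$. Write $F_2(v)=\nabla\cdot(v\mathbf b)$ with $\mathbf b=\frac14(\re w,\ima w)$. For $h\in\R^2$, $0<|h|\le1$, put $\vartheta=(e^{ih\cdot(x,y)}-1)/|h|$ and $u=\vartheta v$. Then
\[
\pd_tu=F_1u+\nabla\cdot(u\mathbf b)+[\vartheta,F_1]v-v\,\mathbf b\cdot\nabla\vartheta.
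\]
The symbol of $F_1$ is locally Lipschitz, with gradient $O(\langle\xi\rangle^2)$. So $[\vartheta,F_1]$ maps $H^{k+2}$ to $H^k$, uniformly in $h$. The derivatives of $\vartheta$ are uniformly bounded as well.

As $F_1$ is skew-adjoint and $\mathbf b$ is real and smooth, the usual energy estimate bounds $u$ in $L^\infty([0,T];H^k)$ uniformly in $h$. Letting $h\to0$ along the axes, we get $v\in L^\infty([0,T];Y^k)$ for every $k$. Finally, $F:Y^{k+3}\to Y^k$ is continuous and bounded on bounded sets. The equation then gives $v\in C^1([0,T];Y^k)$ for every $k$.

\end{document}
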